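# From the Foldy–Lax equations to radiative transfer: scattering by a random cloud of sound-soft obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A plane wave of fixed real frequency is scattered by about $L^2$ randomly placed sound-soft obstacles in a region about $L$ wavelengths across. The obstacles have arbitrary shape and size, and the cloud has arbitrary optical depth. We prove that, as $L\to\infty$, the differential cross-section converges in probability to the one predicted by Foldy and Lax. It consists of a diffraction peak, determined by their effective wavenumber, and a diffuse part, determined by the radiative transfer equation. No absorption, frequency averaging, smallness condition or closure hypothesis is assumed.

## 1. Introduction

### 1.1 The problem and previous results

Foldy [11] and Lax [13] introduced their equations to describe scattering by a random cloud of particles. They made two predictions.

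1. The mean field has wavenumber $k_{\rm eff}^2=k^2+4\pi nF$, where $n$ is the number density and $F$ is the forward amplitude of one particle.
2. The remaining energy obeys a transport equation.

Both rest on a closure hypothesis: the field exciting a particle may be replaced by the field that would be there without it. Current derivations of radiative transfer from the Foldy–Lax equations still assume such approximations [8]. The rigorous results are of two kinds.

**Small obstacles in a fixed region.** Challa and Sini [6] justified the Foldy–Lax algebraic system for $M$ obstacles of diameter $a$ and separation $d$ when $\sqrt{M-1}\,a/d$ is small. Their invertibility criterion requires $\cos(k|z_i-z_j|)\ge0$ for the centres $z_i$. Later work treats denser clusters and derives effective media [1, 3, 5]. In these homogenization regimes the cloud spans a bounded number of wavelengths, and prediction 2 is not seen.

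**Time-dependent kinetic limits.** Eng and Erdős [9] derived the linear Boltzmann equation from the Schrödinger equation at low density, building on the weak-coupling theory of Spohn [15] and Erdős and Yau [10]. Mikkelsen [14] extended this to general initial data. Both low-density theorems require a smooth, sufficiently small single-site potential and give convergence in expectation. Black, Drogin and Hernández [4] reach diffusive scales for the weakly coupled Anderson model, at spectral parameters off the real axis.

To my knowledge, radiative transfer has not been derived for waves among impenetrable obstacles. Nor has it been derived for a lossless random cloud at a fixed real frequency, where resonances can lie very close to the real axis. This paper does both.

### 1.2 The model

Choose units with $k=1$. Let $K$ be any compact subset of an open ball $B(0,b)\subset\mathbb R^3$ with connected complement. Let $dO$ be any probability law on $SO(3)$. Let $\rho\ge0$ be supported in $B(0,1)$, with $\sqrt\rho$ Lipschitz.

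A *particle* $p=(x_p,O_p)$ occupies $K_p=x_p+O_pK$. A finite set of particles is *admissible* if its centres are more than $2b$ apart. The cloud $X$ is the Poisson process of intensity
$$d\lambda(p)=L^{-1}\rho(x/L)\,dx\,dO,$$
conditioned to be admissible. Write $K_X=\bigcup_{p\in X}K_p$.

Fix $\theta\in S^2$. The total field $e^{i\theta\cdot x}+u^s$ solves $(\Delta+1)u=0$ outside $K_X$ and vanishes on $K_X$ in the $H^1_0$ sense. The scattered field is outgoing:
$$u^s(r\omega)=r^{-1}e^{ir}U^\infty_X(\omega)+O(r^{-2}).$$
There are $M\asymp L^2$ particles and $d\lesssim L^{1/3}$, so $\sqrt M\,a/d\to\infty$. The mean free path is comparable to $L$, and all orders of scattering contribute.

### 1.3 Results

Let $F_O(\omega,\omega')$ be the far field of the single obstacle $OK$ for incident direction $\omega'$. Put
$$F_*=\int F_O(\theta,\theta)\,dO,\qquad \sigma(\omega,\omega')=\int|F_O(\omega,\omega')|^2dO,\qquad \sigma_t(\omega')=\int\sigma(\omega,\omega')\,d\omega .$$
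The optical theorem gives $\sigma_t(\theta)=4\pi\operatorname{Im}F_*$. The envelope of a wave with the Foldy–Lax wavenumber is
$$\mathcal A(x)=\exp\Big(2\pi iF_*\int_0^\infty\rho(x-s\theta)\,ds\Big).$$
Behind the cloud it equals $\mathcal A_\infty(y)=\mathcal A(y+2\theta)$, $y\in\theta^\perp$.

For $\eta\ge0$ let $I_\eta(x,\omega)$ solve the radiative transfer equation
$$(\omega\cdot\nabla+\eta+\rho\sigma_t(\omega))I_\eta=\rho\int\sigma(\omega,\omega')I_\eta(x,\omega')\,d\omega'+\rho\,\sigma(\omega,\theta)e^{-\eta\theta\cdot x}|\mathcal A|^2\tag{1.1}$$
with no incoming radiation. Precisely, consider the unit-speed random flight that turns from $\omega'$ to $\omega$ at rate $\rho(x)\sigma(\omega,\omega')$. Then $I_\eta$ is its occupation density, when it is started from the last term of (1.1) and killed at rate $\eta$.

Each free flight is the last one with probability bounded below. So the expected time in any bounded set is finite, and the flight has a final direction. For $\eta=0$ the final direction has density
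$$J(\omega)=\int_{\omega^\perp}I_0(y+2\omega,\omega)\,dy .$$

**Theorem A.** *As $L\to\infty$, the following hold in probability.*

*(a) For every $m\in C(S^2)$,*
$$L^{-2}\int_{S^2} m\,|U_X^\infty|^2d\omega\ \longrightarrow\ m(\theta)\int_{\theta^\perp}|1-\mathcal A_\infty|^2dy+\int_{S^2}mJ\,d\omega .$$

*(b) Put $\omega_v=(\theta+v/L)/|\theta+v/L|$ for $v\in\theta^\perp$. Then, in $L^2_{\rm loc}(dv)$,*
$$L^{-2}U^\infty_X(\omega_v)\ \longrightarrow\ \frac i{2\pi}\int_{\theta^\perp}(1-\mathcal A_\infty(y))e^{-iv\cdot y}dy .$$

Part (b) is prediction 1, including the phase. Part (a) is prediction 2. Both describe a single typical cloud.

We first prove a version with absorption, which also describes the field inside the cloud. Write $D=-i\nabla$ and $\langle u,v\rangle=\int u\bar v$.

**Theorem B.** *Fix $0<\eta\le1$ and let $\kappa=\sqrt{1+i\eta/L}$. Let $u^s\in H^1(\mathbb R^3)$ be the field scattered from $e^{i\kappa\theta\cdot x}$ at wavenumber $\kappa$. Put $c^s=e^{-\eta\theta\cdot x/2}(\mathcal A-1)$. For $\psi\in L^2(\mathbb R^3)$ and $a\in C_c^\infty(\mathbb R^6)$, in probability,*
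$$\int e^{-iL\theta\cdot x}u^s(Lx)\psi(x)\,dx\to\int c^s\psi,$$
$$L^{-3}\langle a(x/L,D)u^s,u^s\rangle\to\int a(x,\theta)|c^s|^2dx+\iint aI_\eta\,dx\,d\omega .$$

The closure hypothesis itself is proved in Proposition 7. I do not obtain a rate in Theorem A, the interior field at $\eta=0$, or the case of a discontinuous density.

### 1.4 Method

Section 3 bounds the inverse of the Foldy–Lax matrix. Section 4 shows that, near most points, the Green function of the cloud is close to the free one. Combining an $L^4$ resolvent bound with a Poincaré inequality is an idea from [4]. Section 5 derives transport from a commutator identity.

One further observation is used twice. Dilating the centres by $1+s/L$ changes the law of the cloud by only $O(s)$ in total variation, yet it acts like a frequency shift of $s/L$. In Section 4 this identifies the mean Green function. In Section 6, together with analyticity and conservation of energy, it removes the absorption.

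## 2. Preliminaries

Write $e_\xi(x)=e^{i\xi\cdot x}$, $\hat q(\xi)=\int e^{-i\xi\cdot x}q$ and $\psi_L(x)=\psi(x/L)$. Unmarked norms of functions are $L^2$ norms. Fix any $\ell\ge b+1$ and put
$$B_x=B(x,\ell),\qquad [u]_x=\|u\|_{H^1(B_x)},\qquad [u]_X^2=\sum_{p\in X}[u]_{x_p}^2 .$$
Throughout, $L$ is large and constants are independent of $L$ and $X$. In Sections 3–5 they may depend on $\eta$.

### 2.1 The exact Foldy–Lax system

Let $R_0(z)$ have kernel $e^{i\sqrt z|x-y|}/4\pi|x-y|$. Let $H_p^{-1}$ consist of the elements of $H^{-1}(\mathbb R^3)$ supported in $K_p$; we call them charges. Its dual is $H^1_p=H^1(\mathbb R^3)/H_0^1(\mathbb R^3\setminus K_p)$. The quotient map $\gamma_p$ extends to $H^1_{\rm loc}$.

Put $\gamma_X=(\gamma_p)_{p\in X}$ and
$$S_X(z)=\gamma_XR_0(z)\gamma_X^*:\ \bigoplus_p H_p^{-1}\to\bigoplus_p H_p^1 .$$
The field scattered from $u^{\rm in}$ is $R_0\sum_p q_p$, where $S_Xq=-\gamma_Xu^{\rm in}$. This is the Foldy–Lax system with all multipoles retained.

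**Lemma 1.** *Let $X$ be admissible.*

*(a) If $|X|\le n$, $|z-1|\le\frac12$ and $\operatorname{Im}z\ge0$, then $\|S_X(z)^{-1}\|\le C_n$.*

*(b) If $|E|\le2$ and $0<y\le y'\le1$, then*
$$y\|S_X(E+iy)^{-1}\|\le2y'\|S_X(E+iy')^{-1}\|\le C.$$

*Proof.* (a) $S_X(-1)$ is coercive and $S_X(z)-S_X(-1)$ is compact. If $S_Xq=0$, then $R_0\sum q_p$ is an outgoing solution with zero Dirichlet data. It vanishes by Rellich's lemma and unique continuation [7], or by the energy identity if $\operatorname{Im}z>0$. So $q=0$, and $S_X$ is invertible.

For uniformity, identify the spaces $H^{\pm1}_p$ by rigid motions. Any sequence of pairs $(X,z)$ has a subsequence along which $z$ and the rotations converge, and each $x_p-x_{p'}$ converges or tends to infinity. Then $S_X(z)$ converges in norm to a block diagonal operator. Its blocks are invertible by the preceding argument.

(b) For $\operatorname{Im}z>0$, the symbol $(|\xi|^2-z)^{-1}$ has modulus comparable to $(1+|\xi|^2)^{-1}$ and lies in a sector of angle less than $\pi$. Disjoint cutoffs give $\|\sum q_p\|_{H^{-1}}^2\asymp\sum\|q_p\|^2_{H^{-1}}$. Hence $S_X(z)$ is invertible and $\|S_X(E+i)^{-1}\|\le C$.

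For $v\ne0$, the function $\phi(z)=-\langle S_X(z)^{-1}v,v\rangle$ maps the upper half-plane into itself. The Schwarz–Pick lemma gives $|\phi'|\le|\phi|/\operatorname{Im}z$, so $y|\phi(E+iy)|$ is nondecreasing. Finally, an operator norm is at most twice the numerical radius. ∎

For $\operatorname{Im}z>0$, the Dirichlet resolvent outside $K_X$ is
$$R=R_X(z)=R_0-R_0\gamma_X^*S_X^{-1}\gamma_XR_0 .\tag{2.1}$$
Its kernel is symmetric. If $X+p:=X\cup\{p\}$ is admissible, the Schur complement formula gives
$$R_{X+p}=R-R\gamma_p^*\mathcal T_p\gamma_pR,\qquad \mathcal T_p=(\gamma_pR\gamma_p^*)^{-1}=(S_{X+p}^{-1})_{pp}.\tag{2.2}$$
The charge induced on an isolated particle by a field $v$ is $T_pv=-S_{\{p\}}(1)^{-1}\gamma_pv$.

### 2.2 Dilating the centres

Fix $|x_0|\le L$. For real $t$ with $|t-1|\le2/L$, let $X^t$ have centres $x_0+t(x_p-x_0)$, with the shapes, sizes and orientations unchanged. Choose a radial $\chi\in C_c^\infty(B(0,b))$ equal to $1$ near $K$. The diffeomorphism
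$$\Psi(x)=x_0+t(x-x_0)-(t-1)\sum_p\chi(x-x_p)(x-x_p)$$
maps $K_X$ onto $K_{X^t}$. For $u=v\circ\Psi$, $u'=v'\circ\Psi$ and $|z_0|\le2$,
$$t^{-1}\int(\nabla v\cdot\nabla\bar v'-z_0v\bar v')=\int(\nabla u\cdot\nabla\bar u'-t^2z_0u\bar u')+\langle W_tu,u'\rangle .\tag{2.3}$$
The two coefficients of the form $W_t$ are $t^{-1}(\det\Psi')\Psi'^{-1}\Psi'^{-\top}-I$ and $-z_0(t^{-1}\det\Psi'-t^2)$.

These coefficients are supported in the balls $B(x_p,b)$ and vanish at $t=1$. They extend analytically to a fixed complex neighbourhood of $t=1$, and they are real for real $t,z_0$. Therefore
$$|\langle W_tu,u'\rangle|\le C|t-1|[u]_X[u']_X,\qquad |\operatorname{Im}\langle W_tu,u\rangle|\le C|\operatorname{Im}t|\,[u]_X^2\ \text{ if }z_0=1.\tag{2.4}$$

### 2.3 The random cloud

Let $\mathbf 1_p$ indicate that $X+p$ is admissible. The Mecke formula for the Poisson process gives
$$\mathbb E\sum_{p\in X}Y(p,X)=\mathbb E\int\mathbf 1_p\,Y(p,X+p)\,d\lambda(p).\tag{2.5}$$
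Write $\partial_pY=\mathbf 1_p(Y(X+p)-Y(X))$.

**Lemma 2.** *(a) $X$ can be realized as a subset of a Poisson process $\Pi$ of intensity $\lambda$.*

*(b) For bounded Hilbert-space-valued $Y$ and $n\in\{2,4,8\}$,*
$$\mathbb E\|Y-\mathbb EY\|^n\le C\,\mathbb E\Big(\int\|\partial_pY\|^2d\lambda\Big)^{n/2}+C\,\mathbb E\int\|\partial_pY\|^nd\lambda .$$
*This holds for every compactly supported intensity with spatial density $O(1/L)$.*

*(c) The laws of $X^t$ and $X$ differ by at most $CL|t-1|$ in total variation.*

*Proof.* We use the standard birth-and-death coupling. Particles die at rate 1, are proposed at rate $\lambda$, and are accepted when admissible. By (2.5) the law of $X$ is reversible, with Dirichlet form $\mathbb E\int|\partial_pY|^2d\lambda$. Accepting every proposal gives a larger process with Poisson equilibrium. This proves (a).

Run two copies with the same proposals and death clocks. Each discrepancy dies at rate 1 and creates new ones at rate $O(1/L)\le\frac12$. So the expected number of discrepancies decays at least like $e^{-s/2}$ in time $s$. The number of particles is bounded for fixed $L$, so the spectral gap is at least $\frac12$. This is (b) for $n=2$.

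For $n=4,8$, put $Z=\|Y-\mathbb EY\|$ and apply the case $n=2$ to $Z^{n/2}$:
$$\mathbb EZ^n\le(\mathbb EZ^{n/2})^2+C\,\mathbb E\int\big(Z^{n-2}\|\partial_pY\|^2+\|\partial_pY\|^n\big)d\lambda .$$
By interpolation, the first term is at most $\frac14\mathbb EZ^n+C(\mathbb EZ^2)^{n/2}$. Young's inequality finishes (b).

For (c), note that $X^t$ is the same model with exclusion distance $2tb$ and a dilated intensity $\lambda'$. Increasing the exclusion distance amounts to conditioning on the absence of pairs whose distance lies between the two values. By (a), such a pair exists with probability at most $CL^2\cdot L^{-1}|t-1|$.

It remains to change the intensity. Identify intensities with their spatial densities. Since $\sqrt\rho$ is Lipschitz, $\|\sqrt{\lambda'}-\sqrt\lambda\|\le CL|t-1|$. Put $\lambda_s=(1-s)\lambda+s\lambda'$. For $|Y|\le1$, part (b) gives
$$\Big|\frac d{ds}\mathbb E_sY\Big|=\Big|\operatorname{Cov}_s\Big(Y,\sum_{p}\frac{\lambda'-\lambda}{\lambda_s}(x_p)\Big)\Big|\le C\Big(\int\frac{(\lambda'-\lambda)^2}{\lambda_s}\Big)^{1/2}\le\frac{C\|\sqrt{\lambda'}-\sqrt\lambda\|}{\sqrt{s(1-s)}} .$$
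Integrate over $0<s<1$. ∎

We also need a Poisson version of the Ahlswede–Winter inequality [2].

**Lemma 3.** *Let $A_p\ge0$ be operators with $\operatorname{tr}A_p\le\alpha$ and $\|\int A_p\,d\lambda\|\le\alpha$. Then $\mathbb P(\|\sum_{p\in\Pi}A_p\|>s\alpha)\le CL^2e^{-s}$ for $s\ge1$.*

*Proof.* We may assume $\alpha=1$ and, by compression, that the dimension is finite. Let $\Sigma_\tau$ be the sum for intensity $\tau\lambda$, and let $\phi(\tau)=\mathbb E\operatorname{tr}(e^{\Sigma_\tau}-I)$. The Golden–Thompson inequality and $e^{A_p}-I\le2A_p$ give
$$\phi'=\mathbb E\int\operatorname{tr}(e^{\Sigma_\tau+A_p}-e^{\Sigma_\tau})\,d\lambda\le2\,\mathbb E\operatorname{tr}\Big(e^{\Sigma_\tau}\!\int A_p\,d\lambda\Big)\le2\phi+CL^2 .$$
So $\phi(1)\le CL^2$, and Markov's inequality applies. ∎

## 3. A bound on the inverse Foldy–Lax matrix

Fix $0<\eta\le1$, and consider
$$z=1+\zeta/L,\qquad |\operatorname{Re}\zeta|\le1,\quad \eta/2\le\operatorname{Im}\zeta\le L^{1/4}.\tag{3.1}$$
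Let $Q=(|D^2-1|+1/L)^{-1/2}$. Then $R_0=QV_0Q$ with $\|V_0\|\le C$. Moreover
$$\|Qh\|_{H^1}\le CL^{1/2}\|h\|,\qquad \sup_x[Qh]_x+\Big(\int[Qh]_x^4dx\Big)^{1/4}\le C\sqrt{\log L}\,\|h\|.\tag{3.2}$$
The first bound is immediate. For the second, the frequencies outside $\frac12\le|\xi|\le2$ contribute a function of $H^1$ norm $O(\|h\|)$. On the remaining shell, apply the Stein–Tomas inequality $\|\widehat{\phi\,d\omega}\|_{L^4(\mathbb R^3)}\le C\|\phi\|_{L^2(S^2)}$ [16] on each sphere. Then use Cauchy–Schwarz in the radius.

Write $Y\prec Z$ if $\mathbb P(Y>L^\epsilon Z)=O(L^{-N})$ for all $\epsilon,N>0$.

**Proposition 4.** *Uniformly in (3.1),*
$$\Theta:=\log L+\|S_X(z)^{-1}\|+\sup_{\|h\|=1}[Qh]_X\prec1 .$$

*Proof.* Take $X\subset\Pi$. By Poisson tail bounds and a union bound, simultaneously for all balls of radius $s\ge1$,
$$\#\{\text{centres of }\Pi\text{ in the ball}\}\prec1+s^3/L.\tag{3.3}$$

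*Step 1: the last term.* The part of $Q$ with $|\xi|>2$ is bounded from $L^2$ to $H^1$, so (3.3) handles it. For the remaining part $Q'$, the form $h\mapsto[Q'h]_x^2$ has trace $O(\log L)$. Its $\lambda$-integral has norm at most $CL^{-1}\|Q\|^2\le C$. Lemma 3 gives $\sup_{\|h\|=1}[Qh]_\Pi\prec1$. By duality, simultaneously for all charges,
$$\Big\|Q\sum_{p\in\Pi}q_p\Big\|^2\prec\sum_{p\in\Pi}\|q_p\|_{H^{-1}}^2.\tag{3.4}$$

*Step 2: distant pairs.* Fix a small $\epsilon_0>0$ and suppose $\delta:=\operatorname{Im}z\ge L^{\epsilon_0-1}$. Put $r=L^{1/10}$. Let $G$ be the matrix indexed by $\Pi$ with entries $\gamma_pR_0\gamma_{p'}^*$ when $|x_p-x_{p'}|>r$, and zero otherwise. We claim
$$\|G\|^2\prec\beta:=r^{-2}+L^{-\epsilon_0}.\tag{3.5}$$

Split $\Pi$ by fair coin tosses into independent Poisson processes $\Pi'$ and $\Pi''$. Let $G'$ be the part of $G$ with rows in $\Pi'$ and columns in $\Pi''$. Condition on $\Pi''$. Then $G'^*G'=\sum_{p\in\Pi'}G_p^*G_p$, where the row $G_p$ depends only on $p$.

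An entry at distance $s>r$ has a smooth kernel, and its Hilbert–Schmidt norm is at most $Cs^{-1}e^{-c\delta s}$. Summing (3.3) over dyadic $s$ gives
$$\sup_p\operatorname{tr}G_p^*G_p\prec r^{-2}+(L\delta)^{-1}\le\beta .$$
Next write the sum over distant particles as the full sum minus the sum over those within distance $r$. The latter sum has $\prec1$ terms. Using $\|R_0q\|_{H^1}^2\le C\delta^{-1}\|Qq\|^2$ and (3.4),
$$\int\|G_pq\|^2d\lambda(p)\prec\frac1L\Big(\Big\|R_0\sum_{p'} q_{p'}\Big\|_{H^1}^2+\sum_{p'}\|R_0q_{p'}\|^2_{H^1}\Big)\prec\frac1{L\delta}\sum_{p'}\|q_{p'}\|_{H^{-1}}^2 .$$
Lemma 3 now gives $\|G'\|^2\prec\beta$.

Since always $\|G'\|\le C|\Pi|$, it follows that $\mathbb E\|G'\|^{2n}\le C_{n,\epsilon}L^\epsilon\beta^n$ for every $n$. The average of $G'$ over the coin tosses is $G/4$. Jensen's and Markov's inequalities give (3.5).

*Step 3: nearby pairs.* Join two centres when their distance is at most $r$. A connected set of $n$ centres exists with probability at most $C_nL^2(r^3/L)^{n-1}$. This is $O(L^{-N})$ for $n=n(N)$ large.

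Off that event, $S_X-G|_X$ is block diagonal over clusters $Y$ of fewer than $n$ particles, with blocks $S_Y+O(n/r)$. By Lemma 1(a) and (3.5), $\|S_X^{-1}\|\le C_N$ with probability $1-O(L^{-N})$.

For smaller $\operatorname{Im}z$, Lemma 1(b) loses a factor $CL^{\epsilon_0}$. Since $\epsilon_0$ is arbitrary, the proof is complete. ∎

**Convention.** Between numbers, $Y\lessapprox Z$ means $Y\le C_\epsilon L^\epsilon Z$ for every $\epsilon>0$. Between random quantities it means $Y\le C\Theta^CZ$. When a particle is added, $\Theta$ denotes the larger of its values at $X$ and $X+p$.

Inside expectations, these factors cost only $L^\epsilon$. Indeed, $\Theta\le CL$ and $|X|\le CL^3$ always, and all quantities below are polynomially bounded. By Proposition 4 and (2.5), the configurations and pairs $(X,p)$ with $\Theta>L^\epsilon$ therefore contribute $O(L^{-N})$.

From (2.1) and (2.2),
$$R=QVQ\ \text{ with }\ \|V\|\lessapprox1,\qquad \|\mathcal T_p\|\lessapprox1.\tag{3.6}$$

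## 4. The closure hypothesis

Let $R^{xy}=1_{B_x}R1_{B_y}$, acting on $L^2$. Define the symmetric function
$$g(x,y)=\|R^{xy}\|_{HS}+1_{|x-y|\le2\ell}.$$
We write $w=x_p$ for the centre of an added particle.

**Lemma 5.** *Uniformly in $x,y$ and (3.1),*
$$g(x,y)+\int g(x,w)^4dw\lessapprox1,\qquad \|\partial_pR^{xy}\|_{HS}\lessapprox g(x,w)g(w,y),\tag{4.1}$$
$$\mathbb E\|R^{xy}-\mathbb ER^{xy}\|_{HS}^2\lessapprox L^{-1},\qquad \mathbb E\int_{|y|\le L}\|R^{xy}-\mathbb ER^{xy}\|_{HS}^8\,dy\lessapprox L^{-1}.\tag{4.2}$$

*Proof.* Let $r_{x'}=R_X(-1)(\cdot,x')$. By domain monotonicity, $0\le r_{x'}(y)\le e^{-|y-x'|}/4\pi|y-x'|$. So $r_{x'}$ is bounded in $L^1\cap L^2$, and $\|Qr_{x'}\|\lessapprox1$. The resolvent identity gives
$$R(\cdot,x')=r_{x'}+(z+1)QVQr_{x'}.$$
Apply (3.2) and integrate over $x'\in B_x$. This proves the first bound in (4.1).

If $X+p$ is admissible, then $B(w,b)$ does not meet $K_X$. Caccioppoli's inequality in that ball gives $\|\gamma_pR1_{B_y}\|\le Cg(w,y)$. If $|w-y|>2\ell$, there is no source in the ball. Summing over an orthonormal basis then gives the same bound in Hilbert–Schmidt norm. The transposed bounds hold for $1_{B_x}R\gamma_p^*$.

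So (2.2) proves the second bound in (4.1), unless both $x$ and $y$ are within $2\ell$ of $w$. In that case $g(x,w)g(w,y)\ge1$, and we use the first bound for $X$ and for $X+p$.

By (4.1),
$$\int\|\partial_pR^{xy}\|_{HS}^2\,d\lambda\lessapprox L^{-1},\qquad \iint\|\partial_pR^{xy}\|_{HS}^8\,d\lambda\,dy\lessapprox L^{-1}.$$
Lemma 2(b) with $n=2$ and $n=8$ gives (4.2), since $L^3\cdot L^{-4}=L^{-1}$. ∎

**Lemma 6.** *For $z=1+i\eta/L$ and $|x|\le L$, we have $\|\mathbb ER^{xx}-R_0(1)^{xx}\|\lessapprox L^{-1/8}$.*

*Proof.* The function $M(\zeta)=\mathbb ER_X(1+\zeta/L)^{xx}$ is analytic, and $\|M\|\lessapprox1$ in (3.1). We show that it is nearly constant on the segment from $i\eta$ to $iL^{1/8}$.

Let $\zeta$ lie on this segment and put $z_0=1+\zeta/L$. Dilate about $x_0=x$ by $t=1+L^{-5/4}$. Then $t^2z_0=1+(\zeta+h)/L$ with $|h|\asymp L^{-1/4}$.

Suppose no centre lies within $3\ell$ of $x$, and $\Theta\le L^\epsilon$ at the parameter $t^2z_0$. Then $\Psi$ is a pure dilation near $B_x$. By (2.3), for $\phi,\phi'\in L^2(B_x)$,
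$$\langle R_{X^t}(z_0)\phi,\phi'\rangle=t^5\langle\tilde R(\phi\circ\Psi),\phi'\circ\Psi\rangle ,$$
where $\tilde R$ is the Dirichlet inverse of $-\Delta+W_t-t^2z_0$ outside $K_X$.

By (2.4), $\|QW_tQ\|\lessapprox L^{-1}$. A Neumann series gives $\tilde R-R_X(t^2z_0)=QV'Q$ with $\|V'\|\lessapprox L^{-1}$. Also, $\phi\circ\Psi-\phi$ is supported near $x$ and has $H^{-1}$ norm at most $CL^{-1}\|\phi\|$. With (3.2), this yields
$$\|R_{X^t}(z_0)^{xx}-R_X(t^2z_0)^{xx}\|\lessapprox L^{-1}.$$

Our suppositions hold with probability $1-o(1)$. By (4.2) and Lemma 2(c), with probability $1-o(1)$ these two operators are also within $L^{\epsilon-1/2}$ of $M(\zeta)$ and $M(\zeta+h)$ respectively. Some configuration has all these properties. Hence
$$\|M(\zeta+h)-M(\zeta)\|\lessapprox L^{-1/2}.$$
Cauchy's estimate gives $\|M''\|\lessapprox1$ near the segment, so $\|M'(\zeta)\|\lessapprox L^{-1/4}$. Integrating, $\|M(i\eta)-M(iL^{1/8})\|\lessapprox L^{-1/8}$.

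At $\zeta=iL^{1/8}$, formula (2.1) gives
$$\|R^{xx}-R_0^{xx}\|\lessapprox\sum_{p\in X}(1+|x-x_p|)^{-2}e^{-cL^{-7/8}|x-x_p|}.$$
The sum has expectation $O(L^{-1/8})$. Finally, $R_0(z)^{xx}-R_0(1)^{xx}=O(|z-1|)$. ∎

From here until Section 6.2, $z=1+i\eta/L$. Let $f$ be deterministic with $\|f\|\le CL^{1/2}$, and put $u=Rf$. The energy identity, (3.2) and (3.6) give
$$\|u\|_{H^1}^2\le CL^3,\qquad \|Q^{-1}u\|\lessapprox L,\qquad \int[u]_x^4dx\lessapprox L^4.\tag{4.3}$$
By (2.2), an added particle carries the charge $q_p^+=-\mathcal T_p\gamma_pu$, and the field becomes $u_p^+=u+Rq_p^+$. If $X+p$ is not admissible, set $q_p^+=u_p^+=0$. In all cases,
$$\|q_p^+\|_{H^{-1}}\lessapprox[u]_w,\qquad [u_p^+]_x\lessapprox[u]_x+[u]_w.\tag{4.4}$$
The error made by the closure hypothesis is
$$\mathcal E_p=\|q_p^+-T_pu\|_{H^{-1}}+\|u_p^+-u-R_0(1)T_pu\|_{H^1(B(w,\ell-1))}.$$
It should be compared with $\int[u]_w^2\,d\lambda=O(L^2)$.

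**Proposition 7.** $\displaystyle\ \mathbb E\int\mathcal E_p^2\,d\lambda\lessapprox L^{2-1/8}$.

*Proof. Step 1: the Green function at most points.* Put $\tilde g(x,w)=\|\mathbb ER^{xw}\|_{HS}+1_{|x-w|\le2\ell}$. Define the deterministic set
$$\mathcal N(x)=\{w:\tilde g(x,w)>L^{-1/8}\}.$$
It contains every $w$ with $|w-x|\le2\ell$, and $w\in\mathcal N(x)$ if and only if $x\in\mathcal N(w)$. By (4.1) and Jensen's inequality, $\int\tilde g(x,w)^4dw\lessapprox1$. So $|\mathcal N(x)|\lessapprox L^{1/2}$.

Fix $|x|\le L$. Let $\mathbb E^x$ denote expectation given that no centre lies in $\mathcal N(x)$. This event has probability at least $\frac12$. The conditioned law is our model with $\lambda$ restricted to the complement of $\mathcal N(x)$. By (4.2),
$$\mathbb E^x\int_{w\notin\mathcal N(x),\,|w|\le L}g(x,w)^8dw\lessapprox L^{-1/2}\int\tilde g(x,w)^4dw+L^{-1}\lessapprox L^{-1/2}.$$
Lemma 2(b) with $n=4$ and (4.1) therefore give
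$$\mathbb E^x\|R^{xx}-\mathbb E^xR^{xx}\|_{HS}^4\lessapprox L^{-2}+L^{-3/2}.$$
Also $\|\mathbb E^xR^{xx}-\mathbb ER^{xx}\|\lessapprox L^{-1/2}$, by (4.2).

Now define two random subsets of $B(0,L)$.

- $\mathcal B_1$ consists of the points $x$ for which $\mathcal N(x)$ contains a centre.
- $\mathcal B_2$ consists of the other points at which $\|R^{xx}-R_0(1)^{xx}\|>L^{-1/16}$.

Lemma 6 and Markov's inequality give $\mathbb P(x\in\mathcal B_2)\lessapprox L^{-5/4}$. So $\mathbb E|\mathcal B_2|\lessapprox L^{7/4}$.

*Step 2: these sets carry little energy.* By Cauchy–Schwarz and (4.3),
$$\mathbb E\int_{\mathcal B_2}[u]_x^2dx\lessapprox L^{7/8}L^2=L^{3-1/8}.$$
Since $\mathcal B_1\subset\bigcup_{p\in X}\mathcal N(x_p)$, formulas (2.5) and (4.4) give
$$\mathbb E\int_{\mathcal B_1}[u]_x^2dx\le\mathbb E\int\!\!\int_{\mathcal N(w)}[u_p^+]_x^2\,dx\,d\lambda\lessapprox\frac1L\,\mathbb E\iint_{x\in\mathcal N(w)}([u]_x^2+[u]_w^2)\,dx\,dw\lessapprox L^{5/2}.$$
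Always $\mathcal E_p\lessapprox[u]_w$. So the centres $w\in\mathcal B_1\cup\mathcal B_2$ contribute $\lessapprox L^{2-1/8}$.

*Step 3: the remaining centres.* For these, $X+p$ is admissible and $B_w$ does not meet $K_X$. The kernel of $R-R_0(z)$ solves the Helmholtz equation in each variable on $B_w\times B_w$. Interior regularity, used once in each variable, gives
$$\|R-R_0(1)\|_{H_p^{-1}\to H^1(B(w,\ell-1))}\le CL^{-1/16}.$$
Hence $\mathcal T_p=S_{\{p\}}(1)^{-1}+O(L^{-1/16})$ and $\mathcal E_p\le CL^{-1/16}[u]_w$. These centres contribute $O(L^{2-1/8})$. ∎

## 5. Proof of Theorem B

Fix $\varphi\in C_c^\infty(B(0,3))$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,2)$. With $\kappa=\sqrt z$, put
$$f=(-\Delta-z)(\varphi_Le^{i\kappa\theta\cdot x}),\qquad u=\varphi_Le^{i\kappa\theta\cdot x}+u^s.\tag{5.1}$$
Then $u=Rf$ and
$$(-\Delta-z)u=f+\sum_{p\in X}q_p,\qquad q_p\in H_p^{-1}.\tag{5.2}$$
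Up to $o(L^{1/2})$ in $L^2$, we have $f=L^{-1}(f_0)_Le_\theta$, where $f_0=-2i(\theta\cdot\nabla\varphi)e^{-\eta\theta\cdot x/2}$.

### 5.1 Subsequential limits

By (4.3) and the standard compactness of semiclassical measures [17], we may pass to a subsequence along which
$$e^{-iL\theta\cdot x}\,\mathbb Eu(Lx)\rightharpoonup c\ \text{ in }L^2,\qquad L^{-3}\,\mathbb E\langle a(x/L,D)u,u\rangle\to\int a\,d\mu .$$
Here $\mu$ is a finite positive measure.

The bound on $Q^{-1}u$ shows that frequencies at a fixed distance from $S^2$ contribute $o(L^3)$ to $\mathbb E\|u\|^2_{H^1}$. So $\mu$ lives on $\mathbb R^3\times S^2$.

No mass escapes to spatial infinity either. Pair (5.2) with $(1-\varphi_{sL})u$, $s\ge2$, and take imaginary parts. This gives $\eta\int(1-\varphi_{sL})|u|^2\le CL^3/s$.

Let $\mathcal C$ be a bounded Hermitian form and $\Lambda$ a bounded linear form on $H^1(B_0)$. For $\phi\in C_c(\mathbb R^3)$, we claim
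$$L^{-3}\,\mathbb E\int\phi_L(w)\,\mathcal C(u(w+\cdot))\,dw\to\int\phi(x)\,\mathcal C(e_\omega)\,d\mu,\tag{5.3}$$
$$L^{-3}\,\mathbb E\int\phi_L(w)e^{-i\theta\cdot w}\Lambda(u(w+\cdot))\,dw\to\Lambda(e_\theta)\int\phi\,c.\tag{5.4}$$

For (5.3), by linearity and density we may take $\phi=\psi^2$ with $\psi$ smooth and real. Put $v=\psi_Lu$. By Plancherel's theorem, the integral equals, up to $O(L^2)$,
$$\int\mathcal C(v(w+\cdot))\,dw=(2\pi)^{-3}\int\mathcal C(e_\xi)|\hat v(\xi)|^2d\xi .$$
The function $\mathcal C(e_\xi)$ is smooth and $O(1+|\xi|^2)$, so (5.3) follows.

For (5.4), take $\phi$ smooth. As a function of $y$, in $H^1(B_0)$,
$$\int\phi_L(w)e^{-i\theta\cdot w}u(w+y)\,dw=e_\theta(y)\int\phi_Le_{-\theta}u+O(L^2).$$
Apply $\Lambda$ and take expectations.

### 5.2 The mean field

Write $T_O$ for $T_p$ with $p=(0,O)$. By definition of the far field, $\widehat{T_Oe_{\omega'}}(\omega)=4\pi F_O(\omega,\omega')$.

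Pair (5.2) with $\psi_Le_\theta$, where $\psi\in C_c^\infty$ is real. By (2.5), Proposition 7 and (5.4),
$$L^{-2}\,\mathbb E\sum_p\langle q_p,\psi_Le_\theta\rangle=L^{-2}\,\mathbb E\int\psi_L(w)\langle T_pu,e_\theta\rangle\,d\lambda+o(1)\to4\pi F_*\int\rho\psi c .$$
Therefore
$$-2i\theta\cdot\nabla c-i\eta c=f_0+4\pi F_*\rho c.\tag{5.5}$$
Nonzero solutions of the homogeneous equation grow exponentially as $\theta\cdot x\to-\infty$. So the only $L^2$ solution is $c=e^{-\eta\theta\cdot x/2}\varphi+c^s$. Equation (5.5) also gives
$$(\theta\cdot\nabla+\eta+\rho\sigma_t(\theta))|c|^2=-\operatorname{Im}(f_0\bar c).\tag{5.6}$$

### 5.3 The energy density

Let $m(\xi)$ be real with $\hat m\in C_c^\infty$. The restrictions of such functions are dense in $C(S^2;\mathbb R)$. Put $A=\frac12(\psi_Lm(D)+m(D)\psi_L)$. Choose $\ell$ so that $\hat m$ is supported in $B(0,\ell-1-b)$.

Pair (5.2) with $Au$ and take imaginary parts:
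$$\tfrac1{2i}\langle[\Delta,A]u,u\rangle-\tfrac\eta L\langle Au,u\rangle=\operatorname{Im}\langle f,Au\rangle+\sum_p\operatorname{Im}\langle q_p,Au\rangle.\tag{5.7}$$
Apply $L^{-2}\mathbb E$ and write $a=\psi m$. The left side tends to $\int(\omega\cdot\nabla_xa-\eta a)\,d\mu$. The source term tends to $\int a(x,\theta)\operatorname{Im}(f_0\bar c)\,dx$.

By (2.5), Proposition 7 and Cauchy–Schwarz,
$$\mathbb E\sum_p\operatorname{Im}\langle q_p,Au\rangle=\mathbb E\int\operatorname{Im}\langle q_p^+,Au_p^+\rangle\,d\lambda=\frac1L\,\mathbb E\int(\rho\psi)_L(w)\,\mathcal C(u(w+\cdot))\,dw+o(L^2),$$
where
$$\mathcal C(v)=\int\operatorname{Im}\big\langle T_Ov,\ m(D)(v+R_0(1)T_Ov)\big\rangle\,dO .$$
For $q=T_Oe_\omega$, the optical theorem and $\operatorname{Im}R_0(1)=\pi\delta(D^2-1)$ give
$$\operatorname{Im}\langle q,m(D)e_\omega\rangle=m(\omega)\int|F_O(\omega',\omega)|^2d\omega',$$
$$\operatorname{Im}\langle q,m(D)R_0(1)q\rangle=-\int m(\omega')|F_O(\omega',\omega)|^2d\omega'.$$
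Thus $\mathcal C(e_\omega)=\int\sigma(\omega',\omega)(m(\omega)-m(\omega'))\,d\omega'$.

The generator of the random flight is
$$\mathcal La=\omega\cdot\nabla_xa+\rho\int\sigma(\omega',\omega)(a(x,\omega')-a(x,\omega))\,d\omega'.$$
By (5.3), the limit of (5.7) is
$$\int(\mathcal L-\eta)a\,d\mu=\int a(x,\theta)\operatorname{Im}(f_0\bar c)\,dx .$$
By (5.6), the measure $\nu=\mu-|c|^2dx\,\delta_\theta$ therefore satisfies
$$\int(\eta-\mathcal L)a\,d\nu=\iint a\,\rho\,\sigma(\omega,\theta)|c|^2dx\,d\omega .$$
This is the weak form of (1.1).

It has only one finite signed solution. Indeed, let $\nu'$ be the difference of two solutions, and put $\Gamma=\sup\rho\sigma_t$. Then
$$(\omega\cdot\nabla+\eta+\Gamma)\nu'=(\Gamma-\rho\sigma_t)\nu'+\rho\int\sigma\,\nu'.$$
The right side has total variation at most $\Gamma\|\nu'\|$. Integration along rays gives $(\eta+\Gamma)\|\nu'\|\le\Gamma\|\nu'\|$, so $\nu'=0$.

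Hence $\nu=I_\eta\,dx\,d\omega$, and no subsequence was needed. Subtract the incident term in (5.1), using the limit $c$ for the cross terms. This proves Theorem B in expectation.

### 5.4 Concentration

Let $A$ be any deterministic operator on $L^2$ with $\|A\|\le C$, and put $Y=L^{-3}\langle Au^s,u^s\rangle$. We have $\partial_pu^s=Rq_p^+$ and $\|Rq_p^+\|^2\lessapprox L[u]_w^2$. Hence
$$|\partial_pY|\lessapprox L^{-3}[u]_w\big([R^*Au^s]_w+[R^*A^*u^s]_w+L[u]_w\big).$$
By (3.2), (3.6) and (4.3), $[u]_w$ has $L^4(dw)$ norm $\lessapprox L$, and the bracket has $L^4(dw)$ norm $\lessapprox L^2$. Lemma 2(b) gives
$$\operatorname{Var}Y\lessapprox L^{-1}L^{-6}L^2L^4=L^{-1}.$$
The same argument applies to $L^{-3}\langle u^s,\phi\rangle$ when $\|\phi\|\le CL^{3/2}$. This proves Theorem B. ∎

Since no mass escapes to infinity, the conclusion also holds for the observable $(1-\varphi_L)m(D)(1-\varphi_L)$.

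## 6. Proof of Theorem A

In this section, constants $C$ do not depend on $\eta$.

### 6.1 The far field with absorption

Given a scattered field at $\kappa=\sqrt{1+\zeta/L}$, $|\zeta|\le1$, put
$$j=[\Delta,\varphi_L]u^s,\qquad U(\omega)=\frac\kappa{4\pi}\hat j(\kappa\omega).\tag{6.1}$$
Then $(1-\varphi_L)u^s=R_0(\kappa^2)j$. So $U/\kappa$ is the far field of $u^s$.

The function $j$ is supported in $B(0,3L)$. The Agmon–Hörmander trace inequality [12, Theorem 7.1.26] gives
$$t^2\|\hat j(t\,\cdot)\|^2_{L^2(S^2)}\le CL\|j\|^2\qquad(t>0).\tag{6.2}$$
Expanding $e^{-i(t-1)\omega\cdot x}$ in a power series extends this bound to complex $t$ with $|t-1|\le4/L$. In particular,
$$L^{-1}\|U\|_{L^2(S^2)}+L^{-2}\|U\|_\infty\le CL^{-1/2}\|j\|\le CL^{-3/2}\|u^s\|_{H^1(B(0,3L))}.\tag{6.3}$$

**Lemma 8.** *Let $\zeta=i\eta$. As $L\to\infty$ and then $\eta\to0$, both conclusions of Theorem A hold for $U$. In the same limit, in probability,*
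$$L^{-2}\big(4\pi\operatorname{Im}U(\theta)-\|U\|^2_{L^2(S^2)}\big)\to0.\tag{6.4}$$

*Proof.* Integration by parts gives
$$\hat j(\kappa\omega)=\int u^se^{-i\kappa\omega\cdot x}(2i\kappa\,\omega\cdot\nabla\varphi_L-\Delta\varphi_L)\,dx.$$
By Theorem B, for each $v$,
$$L^{-2}U(\omega_v)\to\frac i{2\pi}\int(\mathcal A-1)e^{-iv\cdot x}\,\theta\cdot\nabla\varphi\,dx=\frac i{2\pi}\int_{\theta^\perp}(1-\mathcal A_\infty)e^{-iv\cdot y}dy.\tag{6.5}$$
For fixed $\eta$, the left side is bounded deterministically by (6.3). Dominated convergence gives conclusion (b).

For (a), it suffices to take $m$ as in Section 5.3. Plancherel's theorem gives
$$\frac\eta L\langle m(D)R_0j,R_0j\rangle=\int_{-L}^\infty\frac{\eta\,\mathcal G(s)\,ds}{\pi(s^2+\eta^2)},\qquad \mathcal G(s)=\frac t{16\pi^2}\int m(t\omega)|\hat j(t\omega)|^2d\omega ,$$
where $t=\sqrt{1+s/L}$. By (6.2), $|\mathcal G(s)|\le CL\|j\|^2/t$. By its complex extension and Cauchy's estimate,
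$$\Big|\mathcal G(s)-\int m|U|^2\Big|\le C(|s|+\eta)L\|j\|^2\qquad(|s|\le1).$$
Splitting the integral at $|s|=\sqrt\eta$ gives
$$\Big|L^{-2}\int m|U|^2-\eta L^{-3}\langle m(D)R_0j,R_0j\rangle\Big|\le C\sqrt\eta\,L^{-1}\|j\|^2.$$
The mass of $I_\eta$ and of $|c^s|^2$ in $B(0,4)$ is bounded uniformly in $\eta$. So Section 5 gives $\limsup_LL^{-1}\mathbb E\|j\|^2\le C$, and the right side is negligible as $\eta\to0$.

As $L\to\infty$, the term $\eta L^{-3}\langle m(D)R_0j,R_0j\rangle$ converges in probability to
$$m(\theta)\,\eta\int(1-\varphi)^2|c^s|^2dx+\eta\iint(1-\varphi)^2mI_\eta\,dx\,d\omega .$$
As $\eta\to0$, the first term tends to $m(\theta)\int|1-\mathcal A_\infty|^2$. The second is an Abel mean along the random flight, so it tends to $\int mJ$. This gives (a).

Finally, the total mass of $J$ is that of the source:
$$\int J=\int\rho\,\sigma_t(\theta)|\mathcal A|^2dx=\int_{\theta^\perp}(1-|\mathcal A_\infty|^2)\,dy.$$
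Hence $L^{-2}\|U\|^2\to2\int(1-\operatorname{Re}\mathcal A_\infty)$. By (6.5) at $v=0$, the quantity $4\pi L^{-2}\operatorname{Im}U(\theta)$ has the same limit. ∎

### 6.2 Complex dilation of the cloud

Let $\triangle$ be the closed triangle with vertices $-1,1,i$. For $\zeta\in\triangle$, put $z=1+\zeta/L$ and $\kappa=\sqrt z$. Take $W_\kappa$ from Section 2.2, with $x_0=0$ and $z_0=1$. Consider the problem
$$(-\Delta+W_\kappa-z)v=0\ \text{ off }K_X,\qquad v=0\ \text{ on }K_X,\qquad v-e^{i\kappa\theta\cdot x}\ \text{ outgoing}.\tag{6.6}$$
Pose it on $B(0,4L)$ with the Dirichlet-to-Neumann boundary condition. It is then a Fredholm problem of index zero, depending analytically on $\zeta$ near $\triangle$. When it is uniquely solvable, define $U_\zeta$ by (6.1).

For real $\zeta$, (2.3) shows that (6.6) is the pullback of the scattering problem for $X^\kappa$ at wavenumber 1. So it is uniquely solvable, and
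$$U_\zeta=U^\infty_{X^\kappa},\qquad \|U_\zeta\|^2=4\pi\operatorname{Im}U_\zeta(\theta)\qquad(-1\le\zeta\le1).\tag{6.7}$$

Fix a small $\epsilon>0$. We work on the event that $\Theta\le L^\epsilon$ at both $z_1=1+i/L$ and $1+i\eta/L$. Its probability tends to 1.

Let $y=\operatorname{Im}\zeta>0$. Suppose $u\in H_0^1(\mathbb R^3\setminus K_X)$ solves $(-\Delta+W_\kappa-z)u=f$ with $f\in L^2$. Then
$$u=R_X(z_1)\big(f+(z-z_1)u-W_\kappa u\big).$$
By (3.6) and (2.4), $[u]_X\lessapprox L^{1/2}\|f\|+L^{-1/2}\|u\|+L^{-1}[u]_X$. The last term can be absorbed, so
$$[u]_X\lessapprox L^{-1/2}(L\|f\|+\|u\|).\tag{6.8}$$
The imaginary part of the energy identity, together with (2.4), gives
$$\frac yL\|u\|^2\le\|f\|\|u\|+C\frac yL[u]_X^2 .$$
Insert (6.8), and then use the real part of the energy identity. Uniformly for $0<y\le1$, we obtain
$$\|u\|_{H^1}\le CL\|f\|/y.\tag{6.9}$$

Thus (6.6) is uniquely solvable on all of $\triangle$. The function $\Phi(\zeta)=U_\zeta/L\in L^2(S^2)$ is analytic, and $H(\zeta)=4\pi L^{-2}\operatorname{Im}U_\zeta(\theta)$ is harmonic. Both are continuous on $\triangle$. With $f$ as in (5.1), estimates (6.9) and (6.3) give
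$$\|\Phi(\zeta)\|^2+|H(\zeta)|\le C(\operatorname{Im}\zeta)^{-2}.\tag{6.10}$$

At $\zeta=i\eta$, this solution $u$ differs from that of Section 5 by $-R_X(z)W_\kappa u$. By (6.8), the difference has $H^1$ norm $\lessapprox L^{1/2}$ for fixed $\eta$. By (6.3), Lemma 8 therefore applies to $U_{i\eta}$ as well.

### 6.3 Passing to the real axis

Let $\varpi$ be harmonic measure on $\partial\triangle$ seen from $i\eta$. The mean value property for $\Phi$ and $H$ gives
$$\mathcal V:=\int\|\Phi-\Phi(i\eta)\|^2d\varpi=\int(\|\Phi\|^2-H)\,d\varpi+\big(H(i\eta)-\|\Phi(i\eta)\|^2\big).\tag{6.11}$$
By (6.7), the integrand on the right vanishes on the real side of the triangle.

For the other two sides, use the harmonic function
$$\operatorname{Im}\big[(1-\zeta)^{-2}-(1+\zeta)^{-2}\big].$$
It is nonnegative in the triangle and at least $\frac12(\operatorname{Im}\zeta)^{-2}$ on those sides. At $i\eta$ it is at most $4\eta$. By Fatou's lemma, the integral of $(\operatorname{Im}\zeta)^{-2}$ over those sides against $\varpi$ is at most $8\eta$.

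By (6.10), the integral on the right of (6.11) is therefore $O(\eta)$. The remaining term is controlled by (6.4). Hence
$$\mathcal V\to0\quad\text{in probability, as }L\to\infty\text{ and then }\eta\to0.\tag{6.12}$$
The slanted sides have harmonic measure $O(\eta)$. Comparison with the half-plane gives $\varpi([-\sqrt\eta,\sqrt\eta])\ge1-C\sqrt\eta$.

For $\Phi\in L^2(S^2)$, let $\mathcal D(\Phi)$ be the minimum of 1 and one of the following errors.

- For (a), with $m\ge0$: the distance from $(\int m|\Phi|^2)^{1/2}$ to the square root of the claimed limit.
- For (b): the distance from $v\mapsto L^{-1}\Phi(\omega_v)$ to the claimed limit, in $L^2$ of a fixed disc.

In both cases $\mathcal D$ is Lipschitz, uniformly in $L$.

For real $|s|\le\sqrt\eta$, Lemma 2(c) and (6.7) give
$$\mathbb E\,\mathcal D(U^\infty_X/L)\le\mathbb E\,\mathcal D(\Phi(s))+C\sqrt\eta .$$
Average this over $|s|\le\sqrt\eta$ against $\varpi$, and use the Lipschitz bound. As $L\to\infty$,
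$$\mathbb E\,\mathcal D(U^\infty_X/L)\le\mathbb E\,\mathcal D(\Phi(i\eta))+C\,\mathbb E\min(1,\sqrt{\mathcal V})+C\sqrt\eta+o(1).$$
The expectations on the right are taken on the event of Section 6.2.

Let $L\to\infty$ and then $\eta\to0$. The right side tends to zero, by Lemma 8 and (6.12). The left side does not depend on $\eta$. This proves Theorem A. ∎

## References

1. B. Ahmad, D. P. Challa, M. Kirane, M. Sini, *The equivalent refraction index for the acoustic scattering by many small obstacles: with error estimates*, arXiv:1408.3867.
2. R. Ahlswede, A. Winter, *Strong converse for identification via quantum channels*, IEEE Trans. Inform. Theory 48 (2002).
3. A. Bendali, P.-H. Cocquet, S. Tordeux, *Approximation by multipoles of the multiple acoustic scattering by small obstacles in three dimensions and application to the Foldy theory of isotropic scattering*, Arch. Ration. Mech. Anal. 219 (2016).
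4. A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.
5. A. Bouzekri, M. Sini, *The Foldy–Lax approximation for the full electromagnetic scattering by small conductive bodies of arbitrary shapes*, arXiv:1802.03082.
6. D. P. Challa, M. Sini, *On the justification of the Foldy–Lax approximation for the acoustic scattering by small rigid bodies of arbitrary shapes*, arXiv:1308.3228.
7. D. Colton, R. Kress, *Inverse Acoustic and Electromagnetic Scattering Theory*, Springer.
8. A. Doicu, M. I. Mishchenko, *Overview of methods for deriving the radiative transfer theory from the Maxwell equations. I*, J. Quant. Spectrosc. Radiat. Transfer 220 (2018), 123–139.
9. D. Eng, L. Erdős, *The linear Boltzmann equation as the low density limit of a random Schrödinger equation*, arXiv:math-ph/0412044.
10. L. Erdős, H.-T. Yau, *Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation*, arXiv:math-ph/9901020.
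11. L. L. Foldy, *The multiple scattering of waves. I*, Phys. Rev. 67 (1945), 107–119.
12. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
13. M. Lax, *Multiple scattering of waves*, Rev. Mod. Phys. 23 (1951), 287–310.
14. S. Mikkelsen, *Schrödinger evolution in a low-density random potential: annealed convergence to the linear Boltzmann equation for general semiclassical Wigner measures*, arXiv:2303.05176.
15. H. Spohn, *Derivation of the transport equation for electrons moving through random impurities*, J. Stat. Phys. 17 (1977).
16. E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993, Chapter IX.
17. M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012, Chapter 5.
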